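# Absolutely continuous spectrum for the Anderson model on every nonamenable Cayley graph

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the weakly disordered Anderson model has absolutely continuous spectrum on every nonamenable unimodular transitive graph, in particular on every Cayley graph of every finitely generated nonamenable group. For potentials uniform on $[-\lambda,\lambda]$ it suffices that $\lambda\le d-\rho$, where $d$ is the degree and $\rho$ is the norm of the adjacency operator. Gaussian and Cauchy potentials are also treated. The proof combines a Denisov-type entropy inequality with a new lemma showing that, at singular energies, resonances at distant sites do not cluster.

## 1. Introduction

Let $\mathbb G$ be an infinite connected vertex-transitive graph of finite degree $d$, with root $o$ and adjacency operator $A$. Put $\rho=\|A\|$. Throughout, $\mathbb G$ is

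- *nonamenable*: $\rho<d$;
- *unimodular*: $\sum_yF(o,y)=\sum_yF(y,o)$ for every automorphism-invariant $F\ge0$.

All Cayley graphs of finitely generated nonamenable groups and all regular hyperbolic tilings qualify [LP].

The Anderson model is $H=A+V$ on $\ell^2(\mathbb G)$, where the $V_x$ are independent with a common density $p\le p_+<\infty$. We assume that $p$ vanishes outside an open interval $U$, possibly unbounded, and is bounded away from zero on compact subsets of $U$.

Let $\mu_x$ be the spectral measure of $\delta_x$. There is a deterministic Borel set $\mathcal A$ such that almost surely every $\mu_x$ is equivalent to Lebesgue measure on $\mathcal A$ and is singular off $\mathcal A$ (Lemma 4). The extended states problem is to show that $|\mathcal A|>0$ at weak disorder.

### Previous results

On regular trees the problem was solved by Klein [K], with other proofs in [ASW, FHS]. Aizenman and Warzel [AW1] found the resonance criterion on trees. They showed that extended states reach the spectral edge for weak bounded disorder, and occur in $(\rho,d)$ for weak unbounded disorder. See [AL, DS] for refinements. The existence result extends to trees of finite cone type and to tree-strips [KLW, KS, S], and was expected to hold much more generally [S].

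On general transitive graphs, [AW2] obtains continuous spectrum conditionally on hypotheses about tunnelling amplitudes. One of these hypotheses limits the correlations between resonances.

The closest result is that of Becker and Oltman [BO]. They proved $|\mathcal A|>0$ on the $\{4,5\}$ hyperbolic tiling and its products with $\mathbb Z^k$, and obtained whole intervals there for truncated Cauchy laws. Their proof uses geodesic counts and a rapid-decay estimate for those graphs. A recent preprint [O] treats the amenable graphs $\mathbb Z^k$, $k\ge3$, by different methods.

### New results

We need no geometric assumption beyond the two above. Let $N_n$ be the number of geodesic paths of length $n$ starting at $o$. This sequence is submultiplicative, and we put $\mathrm{geo}=\lim N_n^{1/n}$.

**Theorem 1 (bounded disorder).** *Let $U=(a,b)$ be bounded. Put $\sigma=\sigma(A)+[a,b]$ and $E_+=\max\sigma=\rho+b$.*

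*(a) If $\mathbb E\log(E_+-V_o)<\log d$, then $|\mathcal A\cap(E_+-\varepsilon,E_+)|>0$ for every $\varepsilon>0$. The hypothesis holds whenever $b-\mathbb EV_o\le d-\rho$.*

*(b) If the logarithmic capacity of $\sigma$ is less than $\mathrm{geo}$, then $|\mathcal A|>0$.*

*In particular, for the uniform law on $[-\lambda,\lambda]$, $H$ almost surely has absolutely continuous spectrum if $0<\lambda\le d-\rho$ or $0<\lambda<2\,\mathrm{geo}-\rho$.*

**Theorem 2 (unbounded disorder).** *Let $V_x=\lambda W_x$, where the law of $W_x$ is fixed and $U=\mathbb R$. Let $J\subset(\rho,d)$ be a nondegenerate compact interval.*

*(a) If $W_x$ is standard Cauchy, then $|J\setminus\mathcal A|=0$ for all small $\lambda>0$. Hence almost surely $J\subset\sigma(H)$ and the spectrum in $J$ is purely absolutely continuous.*

*(b) If $W_x$ has all moments, as in the Gaussian case, then $|J\setminus\mathcal A|=O(\lambda^m)$ as $\lambda\to0$, for every $m$.*

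Both follow from a criterion valid at every disorder strength. Write $G(x,y;z)=\langle\delta_x,(H-z)^{-1}\delta_y\rangle$.

**Theorem 3.** *For almost every $E\in(\sigma(A)+U)\setminus\mathcal A$ and every $\varepsilon>0$, there is $L<\infty$ such that*
$$\#\{x:\ \mathbb P(|G(o,x;E+i0)|\ge t)\ge\varepsilon\}\le L/t\qquad\text{for all }t>0.$$

So at these energies the typical Green function is in weak $\ell^1$. This extends the Lyapunov exponent criterion of [AW1] from trees to all our graphs, with no hypothesis on correlations.

To my knowledge, the existence of extended states is new already for the $\{3,7\}$ tiling, for $F_2\times F_2$, and for $SL_3(\mathbb Z)$, which lacks rapid decay. On the graphs of [BO] one has $\mathrm{geo}=k+2+\sqrt2$, so Theorem 1(b) contains their Theorem 1.2. Our results also cover the lamplighter graphs over free groups on which $A$ has pure point spectrum [LNW]. There, disorder creates absolutely continuous spectrum.

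We obtain whole intervals only in Theorem 2(a). In the other cases we obtain purely absolutely continuous spectrum on a deterministic set of positive measure.

### Method and credit

The starting point is Denisov's treatment of decaying potentials on the Bethe lattice [D]. He bounds a logarithmic integral of the resolvent from below by applying Jensen's formula off the spectrum, and then uses concavity of the logarithm to average over the branches. He does this one vertex at a time, which requires a tree. In Section 6 we take $n$ steps at once and average over all random walk paths. At the spectral edge this gains a factor $(d/\rho)^n$ at zero disorder, so nonamenability alone suffices.

Theorem 3 uses the resonance mechanism of [AW1]. Combining resonances with Jensen's formula and a Poincaré inequality is also the scheme of [BO], as is the use of Cauchy averaging with a finite-scale entropy comparison. Proposition 6 is modelled on the Aizenman–Wehr construction [AWe]. The main new ingredient is Lemma 7, which replaces all geometric correlation estimates.

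## 2. Preliminaries

Let $\operatorname{Im}z>0$, let $\Lambda$ be finite, and let $H_{\Lambda^c}$ be the restriction of $H$ to $\ell^2(\Lambda^c)$. The $\Lambda\times\Lambda$ block of $G$ is
$$G_\Lambda=(M_\Lambda+V_\Lambda)^{-1},\qquad M_\Lambda=A_{\Lambda\Lambda}-z-A_{\Lambda\Lambda^c}(H_{\Lambda^c}-z)^{-1}A_{\Lambda^c\Lambda}.\tag{1}$$
The symmetric matrix $M_\Lambda$ depends only on $V_{\Lambda^c}$. The real matrix $D_\Lambda=-\operatorname{Im}M_\Lambda$ is positive semidefinite, and
$$\operatorname{Im}G_\Lambda=G_\Lambda^*D_\Lambda G_\Lambda.\tag{2}$$

Put $\phi_x=G(x,\cdot)/G(x,x)$, and let $G^{(x)}$ be the resolvent of $H_{\{x\}^c}$, extended by zero. Then
$$G(x,x)=\frac1{V_x-\Sigma_x},\qquad G(y,w)=G^{(x)}(y,w)+G(x,x)\phi_x(y)\phi_x(w),\tag{3}$$
where $\Sigma_x$, $\phi_x$ and $G^{(x)}$ do not depend on $V_x$. For $x\ne y$ we write
$$M_{\{x,y\}}=-\begin{pmatrix}\alpha&\tau\\ \tau&\beta\end{pmatrix},\qquad\text{so that}\qquad\phi_x(y)=\frac{\tau}{V_y-\beta}.\tag{4}$$
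By (3) and its consequence $G(x,y)^2=G(x,x)\big(G(y,y)-G^{(x)}(y,y)\big)$,
$$\mathbb P(|G(x,x)|>t)\le 2p_+/t,\qquad \mathbb P(|G(x,y)|>t)\le 9p_+/t.\tag{5}$$
The same bounds hold for $H_{\Lambda^c}$.

Each $G(x,y;\cdot)$ is the Cauchy transform of a finite measure. This measure is nonzero, since its moment of order $\operatorname{dist}(x,y)$ counts the geodesics from $x$ to $y$. Its boundary values are therefore finite and nonzero almost everywhere.

Call $E$ *regular* if almost surely all resolvent entries of $H$ and of all the $H_{\Lambda^c}$ have finite limits at $E+i0$, and all $G(x,y;E+i0)$ are nonzero. By Fubini's theorem almost every $E$ is regular. Formulas (1)–(5) persist at regular energies, with $\tau\neq0$. We omit "$+i0$" from now on. Define
$$\mathcal A=\{E\text{ regular}:\ \mathbb P(\operatorname{Im}G(o,o;E)>0)>0\},$$
and call the other regular energies *singular*. At a singular energy the positive semidefinite kernel $\operatorname{Im}G$ has zero diagonal, so $G$ and all the $M_\Lambda$ are almost surely real.

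The next lemma is known [JL]. We include the short proof.

**Lemma 4.** *Almost surely every $\mu_x$ is equivalent to Lebesgue measure on $\mathcal A$ and singular off $\mathcal A$.*

*Proof.* Let $E\in\mathcal A$. By ergodicity, almost surely $\operatorname{Im}G(y,y)>0$ for some $y$. If also $\operatorname{Im}G(x,x)=0$, then by (2) the nonzero matrix $D_{\{x,y\}}$ annihilates $(1,\phi_x(y))$. By (4) this happens for at most one value of $V_y$. So $\operatorname{Im}G(x,x)>0$ almost surely. Fubini's theorem now identifies $\mathcal A$ as an essential support of $\mu_x^{\rm ac}$.

On $\mathcal A$, the singular part of $\mu_x$ is carried by the set $Z$ of $E\in\mathcal A$ at which $\operatorname{Im}\Sigma_x(E+i\eta)\to0$. This set is almost surely Lebesgue-null and does not depend on $V_x$. Spectral averaging [SW] gives $\mathbb E[\mu_x(Z)\mid V_{\{x\}^c}]\le p_+|Z|=0$. ∎

The same bound shows that a deterministic null set almost surely carries no spectral measure.

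We also need the known spectral gap of Bernoulli shifts (cf. [LN]).

**Lemma 5.** *Let $F_x(V)$ be an automorphism-equivariant family of bounded real random variables. Then*
$$2(d-\rho)\operatorname{Var}F_o\le\sum_{w\sim o}\mathbb E(F_o-F_w)^2.$$

*Proof.* Take the orthogonal Hoeffding decomposition $F_x-\mathbb EF_x=\sum_SF_{x,S}$ over finite nonempty sets $S$. Define the invariant kernel $k\geq0$ by
$$k(x,y)^2=\sum_{S\ni y}\|F_{x,S}\|_2^2/|S|.$$
Then $\operatorname{Var}F_o=\sum_yk(o,y)^2$. By Cauchy–Schwarz, $\operatorname{Cov}(F_o,F_w)\le\sum_yk(o,y)k(w,y)$. Using unimodularity twice,
$$\sum_{w\sim o}\operatorname{Cov}(F_o,F_w)\le\langle k(\cdot,o),Ak(\cdot,o)\rangle\le\rho\sum_xk(x,o)^2=\rho\operatorname{Var}F_o.\qquad∎$$

## 3. The normalized limit of $\operatorname{Im}G$

In Sections 3–5 we fix a singular energy $E$. We write $Q[u]=\langle u,Qu\rangle$.

**Proposition 6.** *On an extension of the probability space there is a random real positive semidefinite kernel $K$ on $\mathbb G$ with the following properties.*

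1. *The law of $(V,K)$ is automorphism-invariant, and $0<K(x,x)<\infty$ almost surely.*
2. *For finite $\Lambda$ put $Q_\Lambda=G_\Lambda^{-1}K_\Lambda G_\Lambda^{-1}$. Then $V_\Lambda$ is independent of $(V_{\Lambda^c},Q_\Lambda)$.*

*Proof.* A superscript $j$ means evaluation at $z=E+i/j$. Put $Y_x^j=\operatorname{Im}G^j(x,x)>0$.

We first show that $Y^j_y/Y^j_x$ is tight in $j$ for $x\ne y$. Let $\Lambda=\{x,y\}$. Choose a real unit top eigenvector $e^j$ of $D^j_\Lambda$, measurably in $V_{\Lambda^c}$. By (2),
$$\frac{Y^j_y}{Y^j_x}\le\frac{\|G^j_\Lambda\|^2}{|G^j(x,x)|^2\,|e^j_1+e^j_2\phi^j_x(y)|^2}.$$
Here $G^j_\Lambda$ and $\phi_x^j(y)$ converge almost surely, and $G(x,x)\ne0$. By (4), the limit $\phi_x(y)$ has no atoms given $V_{\Lambda^c}$. Compactness of the unit circle then gives
$$\sup_{|e|=1}\mathbb P\big(|e_1+e_2\phi_x(y)|\le s\mid V_{\Lambda^c}\big)\to0\qquad(s\to0).$$
Tightness follows by dominated convergence. By symmetry, $\log(Y^j_y/Y^j_x)$ is tight.

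Let $m_j$ be a median of $Y^j_o$. Apply Lemma 5 to $F_x=\min\{1,T^{-1}\log^{\pm}(Y^j_x/m_j)\}$, for each sign. Since $\operatorname{Var}F_o\ge\mathbb P(F_o=0)\mathbb P(F_o=1)\ge\frac12\mathbb P(F_o=1)$, we get
$$\mathbb P\big(|\log(Y^j_o/m_j)|\ge T\big)\le\frac2{d-\rho}\sum_{w\sim o}\mathbb E\min\{1,T^{-2}\log^2(Y^j_w/Y^j_o)\}.$$
The right side tends to zero as $T\to\infty$, uniformly in $j$.

Thus the positive semidefinite kernels $K^j=\operatorname{Im}G^j/m_j$ are tight in the product topology, with diagonal entries tight in $(0,\infty)$. Along a subsequence, $(V,G^j,K^j)$ converges in law to some $(V,G,K)$, and property 1 holds. By (2), $(V,D^j_\Lambda/m_j)$ converges in law to $(V,Q_\Lambda)$. For each $j$, $V_\Lambda$ is independent of $(V_{\Lambda^c},D^j_\Lambda/m_j)$, and independence passes to the limit. ∎

For $x\in\Lambda$ we have $Q_{\{x\}}=K(x,x)/G(x,x)^2=Q_\Lambda[\phi_x|_\Lambda]$. Let $f_x\in(0,\infty)$ be the lower median of $Q_{\{x\}}^{1/2}$ conditional on $V$. The family $f_x$ is equivariant. By property 2, $f_x$ is a function of $V_{\{x\}^c}$.

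Also by property 2, the conditional law of $Q_\Lambda$ given $V$ depends only on $V_{\Lambda^c}$. For $u\in\mathbb R^\Lambda$, let $\mathcal N_\Lambda(u)$ be the lower median of $Q_\Lambda[u]^{1/2}$ under this law. Then $\mathcal N_\Lambda$ is determined by $V_{\Lambda^c}$, and
$$\mathcal N_\Lambda(tu)=|t|\,\mathcal N_\Lambda(u),\qquad f_x=\mathcal N_\Lambda(\phi_x|_\Lambda)\quad\text{a.s. for }x\in\Lambda.\tag{6}$$

## 4. Resonances do not cluster

The variables $\Sigma_x$ and $f_x$ are measurable, so each is almost determined by the potential near $x$. We show that this, together with (6), prevents one resonance from being shared by distant sites. The core is a statement about finite matrices.

Let $M$ be a real symmetric matrix indexed by a finite set $\Lambda$. Assume that no cofactor of $M+\operatorname{diag}v$ vanishes identically in $v\in\mathbb R^\Lambda$. For almost every $v$, there is a unique value $\Sigma_x(v)$ of the $x$-th coordinate that makes the matrix singular. Let $v^x$ be $v$ with this replacement. Define a measure $\nu_x$ by
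$$\int F\,d\nu_x=\int F(v^x)\,p(\Sigma_x(v))\prod_{y\ne x}p(v_y)\,dv_y .$$
For $\nu_x$-almost every $v$, the kernel of $M+\operatorname{diag}v$ is spanned by a real unit vector $u$, and $u(x)\ne0$.

Fix the following data:

- a Borel function $\mathcal N:\mathbb R^\Lambda\to[0,\infty)$ with $\mathcal N(tu)=|t|\mathcal N(u)$;
- real numbers $s_x,c_x$ for $x\in\Lambda$;
- a nonempty compact set $C_0\subset U$ and $r\in(0,1]$ with $C_1:=C_0+[-r,r]\subset U$.

Put $p_1=\inf_{C_1}p>0$ and $\kappa=10^{-4}r$. Call $x$ *good* at $v$ if $u(x)\neq0$ and
$$|v_x-s_x|\le\kappa,\qquad|\log\mathcal N(u/u(x))-c_x|\le\kappa.$$
Otherwise call $x$ *bad*. If $x$ and $w$ are both good, homogeneity gives
$$\big|\log|u(w)/u(x)|-(c_x-c_w)\big|\le2\kappa.\tag{7}$$

**Lemma 7.** *In this setting,*
$$\sum_x\int(1-u(x)^2)\,d\nu_x\le2\sum_x\nu_x(v_x\notin C_0)+15\Big(\frac{p_+}{p_1}\Big)^2\sum_x\nu_x(x\text{ is bad}).$$

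The constants do not depend on $|\Lambda|$ or on $M$.

*Proof.* **Step 1: two-site curves.** Fix $x\ne y$ and generic values of the other coordinates. The Schur complement of $M+\operatorname{diag}v$ on $\{x,y\}$ is
$$\begin{pmatrix}v_x-\alpha&-\tau\\-\tau&v_y-\beta\end{pmatrix},\qquad\tau\neq0 .$$
It is singular exactly on the curve
$$v_x=\alpha+\tau g,\qquad v_y=\beta+\tau/g,\qquad g\in\mathbb R\setminus\{0\}.\tag{8}$$
On this curve $u$ is proportional to $\xi+g\xi'$. Here $\xi,\xi'$ solve the kernel equations at all sites other than $x,y$, and take the values $(1,0)$ and $(0,1)$ at $(x,y)$. They do not depend on $g$. In particular $g=u(y)/u(x)$.

On the curve, $\nu_y$ has density $p(v_x)p(v_y)|\tau|$ with respect to $dg$, and $\nu_x$ has $g^{-2}$ times this density. Hence $\nu:=u(x)^{-2}\nu_x$ does not depend on $x$. On the curve, the measure $u(x)^2u(y)^2\nu$ is
$$p(v_x)p(v_y)\frac{|\tau|\,dg}{\|\xi+g\xi'\|^2}=\text{const}\cdot p(v_x)p(v_y)\,\gamma(dg),\tag{9}$$
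where $\gamma$ is a Cauchy probability law.

Put $\mathsf b=\sum_{w\text{ bad}}u(w)^2$ and $J_i=\{g:v_x,v_y\in C_i\}$ for $i=0,1$. We claim that
$$\gamma(J_0)\le5\int_{J_1}\big(1_{x\text{ bad}}+1_{y\text{ bad}}+\mathsf b\big)\,d\gamma.\tag{10}$$

**Step 2: either (10) holds or $\gamma(J_1)\ge0.9$.** Let $I\subset J_1$ be the set where $x$ and $y$ are both good. If $\gamma(J_1\setminus I)\ge\frac12\gamma(J_0)$, then (10) holds. Otherwise
$$\gamma(I\cap J_0)>\tfrac12\gamma(J_0)>\gamma(J_1\setminus I).$$
So $I$ meets $J_0$, and $\gamma(I)>\frac12\gamma(J_1)$. Let $I'$ be the positive or the negative part of $I$, chosen so that $\gamma(I')>\frac14\gamma(J_1)$. Fix $g_1\in I'$ and put $\ell=\sup_{g\in I'}|g-g_1|>0$.

On $I'$, (7) gives $e^{-4\kappa}\le g/g_1\le e^{4\kappa}$, and each of $v_x,v_y$ varies by at most $2\kappa$. By (8),
$$\ell\le5\kappa|g_1|,\qquad|\tau|\ell\le2\kappa,\qquad|\tau|\ell\le3\kappa g_1^2.$$
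Suppose $|g-g_1|\le1000\ell$. Then $g/g_1\ge\frac12$, and $v_x,v_y$ differ from their values at $g_1$ by at most $6000\kappa$. Those values are within $2\kappa$ of $C_0$, because $I$ meets $J_0$. Hence $g\in J_1$.

Translate and rescale $g$ so that $g_1=0$ and $\ell=1$. We have shown that
$$[-1000,1000]\subset J_1,\qquad\gamma[-1,1]>\tfrac14\gamma(J_1).$$
The density of $\gamma$ is proportional to $|g-\zeta|^{-2}$ for some nonreal $\zeta$. If $|\zeta|\ge100$, then
$$\frac{\gamma[-1,1]}{\gamma[-50,50]}\le\frac1{50}\Big(\frac{1.5}{0.99}\Big)^2<\frac14,$$
a contradiction. So $|\zeta|<100$, and $\gamma(J_1)\ge1-\frac2{9\pi}>0.9$.

**Step 3: if $\gamma(J_1)\ge0.9$, then (10) holds.** Take an orthonormal basis $e,e'$ of $\operatorname{span}(\xi,\xi')$ with $e'=\xi'/\|\xi'\|$. Then $e'(x)=0$, and
$$u=\pm\frac{e+Te'}{\sqrt{1+T^2}},$$
where $T$ is an affine function of $g$ and is standard Cauchy under $\gamma$. With $q_w=e(w)^2+e'(w)^2$, we have
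$$u(w)^2\le q_w,\qquad\int u(w)^2\,d\gamma=q_w/2.$$
Let $\mathcal W=\{w:|e(w)|<2|e'(w)|\}$. Since $\sum_{w\notin\mathcal W}e'(w)^2\le\frac14$, we have $\sum_{w\in\mathcal W}q_w\ge\frac34$.

For $w\in\mathcal W$, the ratio $u(w)/u(x)$ is a nonzero constant times $T+c$, where $|c|<2$. The density of $T+c$ at $t$ is at most $1/|t|$. By (7), the set where $x$ and $w$ are both good therefore has $\gamma$-measure at most $8\kappa$. Consequently
$$\int_{J_1}(1_{x\text{ bad}}+\mathsf b)\,d\gamma\ \ge\sum_{w\in\mathcal W}\int_{J_1}u(w)^2\,1_{x\text{ or }w\text{ bad}}\,d\gamma\ \ge\sum_{w\in\mathcal W}q_w\Big(\frac12-\frac1{10}-8\kappa\Big)>\frac15 .$$
This proves (10).

**Step 4: summation.** The left side of the lemma equals $\sum_{x\ne y}\int u(x)^2u(y)^2\,d\nu$. The part where $v_x\notin C_0$ or $v_y\notin C_0$ is at most $2\sum_x\nu_x(v_x\notin C_0)$. By (9) and (10), the rest is at most
$$5\Big(\frac{p_+}{p_1}\Big)^2\sum_{x,y}\int u(x)^2u(y)^2\big(1_{x\text{ bad}}+1_{y\text{ bad}}+\mathsf b\big)\,d\nu=15\Big(\frac{p_+}{p_1}\Big)^2\int\mathsf b\,d\nu .$$
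Finally, $\int\mathsf b\,d\nu=\sum_x\nu_x(x\text{ is bad})$. ∎

Let $B_R(x)$ be the ball of radius $R$ about $x$. A set is *$R$-separated* if its points are at mutual distances greater than $R$.

**Proposition 8.** *For every $\varepsilon>0$ there is $R$ such that every finite $R$-separated set $\Lambda$ satisfies*
$$\sum_{x\in\Lambda}\mathbb E\Big[p(\Sigma_x)\,;\ \max_{y\in\Lambda\setminus\{x\}}|\phi_x(y)|>\tfrac12\Big]\le\varepsilon|\Lambda|.$$

*Proof.* Choose a compact $C_0\subset U$ with $\mathbb E[p(\Sigma_o);\Sigma_o\notin C_0]\le\varepsilon/20$. Then choose $r,p_1,\kappa$ as above.

Let $\varepsilon'>0$. The variables $\Sigma_x$ and $\log f_x$ are finite real measurable functions of $V_{\{x\}^c}$. So for large $R$ there are functions $s_x,c_x$ of the potential in $B_R(x)\setminus\{x\}$ such that
$$\mathbb P\big(|\Sigma_x-s_x|>\kappa\ \text{ or }\ |\log f_x-c_x|>\kappa\big)\le\varepsilon'.$$
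By transitivity, one $R$ works for all $x$.

Let $\Lambda$ be $R$-separated, and condition on $V_{\Lambda^c}$. This fixes $M_\Lambda$, $\mathcal N_\Lambda$ and all $s_x,c_x$ with $x\in\Lambda$. The cofactor assumption holds because the entries of $G$ are nonzero, so Lemma 7 applies.

At $v^x$ we have $v_x=\Sigma_x$ and $u/u(x)=\phi_x|_\Lambda$. By (6), $\mathbb E\,\nu_x(x\text{ is bad})\le p_+\varepsilon'$. If $|\phi_x(y)|>\frac12$ for some $y\in\Lambda\setminus\{x\}$, then $1-u(x)^2>\frac15$. So the sum in the proposition is at most
$$5\Big(\frac\varepsilon{10}+15\frac{p_+^3}{p_1^2}\varepsilon'\Big)|\Lambda|.$$
Take $\varepsilon'$ small. ∎

## 5. Proof of Theorem 3

Let the singular energy be $E=E_0+v_0$, with $E_0\in\sigma(A)$ and $v_0\in U$. Choose $r>0$ with $[v_0-3r,v_0+3r]\subset U$, and let $p_0>0$ be the infimum of $p$ on that interval. Put $I=[v_0-2r,v_0+2r]$.

**Step 1: $q:=\mathbb P(\Sigma_o\in I)$ is positive.** Take a finitely supported unit vector $\xi$ with $\|(A-E_0)\xi\|<r$. Let $\Lambda$ consist of its support and all neighbours of the support. By (1), $(M_\Lambda+v_0)\xi=(A-E_0)\xi$. So the real symmetric matrix $M_\Lambda+v_0$ has an eigenvalue in $(-r,r)$, say the $k$-th.

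Let $V'_\Lambda$ be an independent copy of $V_\Lambda$. With positive probability, all entries of $V_\Lambda$ lie in $[v_0-2r,v_0-r]$ and all entries of $V'_\Lambda$ lie in $[v_0+r,v_0+2r]$. On this event, move continuously from $V_\Lambda$ to $V'_\Lambda$, one coordinate at a time in a fixed order. The $k$-th eigenvalue changes sign, so it vanishes while some coordinate $x$ is moving inside $I$. Then $\Sigma_x\in I$ for the configuration at the start of that move. Unconditionally, each of these finitely many configurations has the law of $V$. Hence $q>0$.

**Step 2: decoupling.** Fix $\varepsilon\in(0,1)$ and put $\theta=q\varepsilon/2$. We claim that there is $c>0$ such that, for all $x$ and $t$,
$$\mathbb P(|G(o,x)|\ge t)\ge\varepsilon\quad\Longrightarrow\quad\mathbb P\big(\Sigma_x\in I,\ |\phi_x(o)|\ge ct\big)\ge\theta.\tag{11}$$

Approximate $\{\Sigma_x\in I\}$, up to probability $q\varepsilon/8$, by an event $\mathcal D_x$ determined by $V_B$. Here $B$ is a ball about $x$ whose radius does not depend on $x$. Let $V'$ be $V$ with $V_B$ resampled, and use primes for the associated quantities. The event $\{V'\in\mathcal D_x\}$ is independent of $V$. Under the hypothesis of (11), therefore,
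$$\mathbb P\big(|G(o,x)|\ge t,\ \Sigma'_x\in I\big)\ge\tfrac34q\varepsilon .$$

Given $V_{B^c}$, Cramer's rule in (1) writes $G(o,x)$ as a constant times $P_1(V_B)/P_2(V_B)$. The polynomials $P_i$ are affine in each variable, and we normalize their coefficient vectors to have length one. Such polynomials form a compact set, and each is almost surely nonzero. So $\log|P(V_B)|$ is tight, uniformly over this set.

It follows that $\log|G'(o,x)/G(o,x)|$ is tight, uniformly in $x$. By (5), so is $|G'(x,x)|$. Hence for some $c>0$ independent of $x$, we have $|\phi'_x(o)|\ge c|G(o,x)|$ outside an event of probability $q\varepsilon/4$. This proves (11).

**Step 3: counting resonances.** Let $S$ be the set in Theorem 3. Let $\Lambda\subset S$ be $R$-separated, with $1\le n=|\Lambda|<\infty$. Put $Q=Q_{\Lambda\cup\{o\}}$ and $T=Cn$. The constants $R$, $C\ge1/r$ and $c'>0$ are chosen below. Vectors inside $Q[\cdot]$ are restricted to $\Lambda\cup\{o\}$.

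For $x\in\Lambda$, let $\mathcal E_x$ be the event that

1. $\Sigma_x\in I$ and $|\phi_x(o)|\ge ct$;
2. $|\phi_x(y)|\le\frac12$ for all $y\in\Lambda\setminus\{x\}$;
3. $|G^{(x)}(y,y)|<T/2$ for all $y\in\Lambda\setminus\{x\}$;
4. $Q[\phi_x]\ge c'$.

Condition 1 has probability at least $\theta$, by (11). By Proposition 8, for large $R$ imposing condition 2 loses at most $\theta/6$ on average over $x$. By (3), condition 3 follows from condition 2 and $\max_{y\in\Lambda}|G(y,y)|\le T/4$. By (5) it therefore loses at most $8p_+/C$, which is below $\theta/6$ for large $C$. Finally, $Q[\phi_x]=Q_{\{x\}}$ is positive and its law does not depend on $x$, so condition 4 loses at most $\theta/6$ for small $c'$. Thus
$$\sum_{x\in\Lambda}\mathbb P(\mathcal E_x)\ge\theta n/2,$$
with $R,C,c'$ independent of $t$ and $\Lambda$.

Let $\mathcal R_x=\mathcal E_x\cap\{T\le|G(x,x)|\le2T\}$. On $\mathcal R_x$, formula (3) gives $|G(y,y)|<T/2+2T/4=T$ for all other $y\in\Lambda$. So the events $\mathcal R_x$ are disjoint.

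Condition on $(V_{\{x\}^c},Q)$. This determines $\mathcal E_x$, and by Proposition 6 the variable $V_x$ still has density $p$. When $V_x=\Sigma_x\pm s$, formula (3) gives
$$K(o,o)=Q[G\delta_o]=Q\big[G^{(x)}\delta_o\pm s^{-1}\phi_x(o)\,\phi_x\big].$$
Suppose $\mathcal E_x$ holds and $s\in[\frac1{2T},\frac1T]$. By the parallelogram law, at least one of the two signs gives $K(o,o)\ge c'(ctT)^2$. Both values of $V_x$ lie where $p\ge p_0$. So, with conditional probability at least $p_0/(2T)$, both $\mathcal R_x$ and this lower bound hold. Summing over the disjoint events,
$$\mathbb P\big(K(o,o)\ge c'(cC\,tn)^2\big)\ge\frac{\theta n}2\cdot\frac{p_0}{2Cn}=\frac{\theta p_0}{4C}.$$

The right side does not depend on $t$ or $n$, and $K(o,o)<\infty$ almost surely. Hence $tn\le L_0$ for a constant $L_0$. Every finite $S'\subset S$ has an $R$-separated subset of size at least $|S'|/|B_R(o)|$. Therefore $|S|\le|B_R(o)|L_0/t$. ∎

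## 6. The entropy inequality and the proof of Theorem 1

Let $\pi_n$ be probability measures on $\mathbb G$ with $\pi_n\ge d^{-n}$ on their supports. For regular $E$ define
$$S_n(E)=\sum_x\pi_n(x)\,\mathbb E\log\frac{|G(o,x;E)|}{\pi_n(x)} .$$
By (5), $\mathbb E\log^+|G(o,x;E)|\le C$ uniformly in $x$ and $E$. Hence
$$S_n(E)\le n\log d+C.\tag{12}$$

**Lemma 9.** *If $E\in\sigma(A)+U$ is singular, then $\limsup_nS_n(E)/n\le0$.*

*Proof.* Fix $\varepsilon>0$. Call $x\in\operatorname{supp}\pi_n$ exceptional if $\mathbb P(|G(o,x)|\ge n^2\pi_n(x))\ge\varepsilon$. By Section 5, at most $2^{k+1}L/n^2$ exceptional points satisfy $2^{-k-1}<\pi_n(x)\le2^{-k}$. Only $O(n)$ values of $k$ occur, so the exceptional points have total mass $O(1/n)$. Now
$$\log\frac{|G(o,x)|}{\pi_n(x)}\le2\log n+\log^+|G(o,x)|+n\log d\cdot1_{\{|G(o,x)|\ge n^2\pi_n(x)\}} .$$
Averaging gives $\limsup S_n/n\le\varepsilon\log d$. ∎

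Now let $U=(a,b)$ be bounded. Since $\|V-\frac{a+b}2\|\le\frac{b-a}2$, we have $\sigma(H)\subset\sigma$. The set $\sigma$ is a finite union of nondegenerate intervals, and it differs from $\sigma(A)+U$ by finitely many points.

Let $\Omega=\widehat{\mathbb C}\setminus\sigma$. Let $\omega_z$ be its harmonic measure, which is absolutely continuous on $\sigma$. Let $\mathfrak g\ge0$ be its Green function with pole at infinity, so that $\mathfrak g(z)=\log|z|-\log\operatorname{cap}\sigma+o(1)$. Lemma 9, (12) and Fatou's lemma give
$$\limsup_n\frac1n\int S_n\,d\omega_z\le\omega_z(\mathcal A)\log d\qquad(z\in\Omega).\tag{13}$$

For the lower bound we use the Poisson–Jensen inequality for Hardy spaces [Du, Chapters 2 and 10]. It applies to any $F\not\equiv0$ analytic on $\Omega$ such that $F(\bar z)=\overline{F(z)}$ and $|F|^{1/4}$ has a harmonic majorant. If $F$ vanishes to order $k$ at infinity, it gives
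$$\int\log|F(E+i0)|\,d\omega_z(E)\ge\log|F(z)|+k\,\mathfrak g(z).\tag{14}$$

The function $F=G(o,x;\cdot)$ qualifies. It is a finite real linear combination of Cauchy transforms of positive measures, each carried by one interval of $\sigma$. Normalize that interval to $[-2,2]$ and put $z=w+w^{-1}$ with $|w|<1$. Then
$$\frac1{z-2\cos\varphi}=\frac w{1-w^2}\cdot\frac{1-w^2}{1-2w\cos\varphi+w^2}.$$
The first factor is in $H^{1/2}$. The second has positive real part, so its integral against a positive measure is also in $H^{1/2}$. The product is in $H^{1/4}$, and adding the resulting majorants gives one for $|F|^{1/4}$ on $\Omega$.

**Proof of Theorem 1(a).** Take $\pi_n(x)=d^{-n}A^n(o,x)$, the law of simple random walk. For real $z>E_+$, the Neumann series in $A(z-V)^{-1}$ converges and has nonnegative terms. Keeping only walks of length $n$ gives
$$|G(o,x;z)|\ge\sum_{o=x_0\sim x_1\sim\dots\sim x_n=x}\ \prod_{i=0}^n\frac1{z-V_{x_i}}.\tag{15}$$
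There are $A^n(o,x)$ terms. Concavity of the logarithm gives
$$\mathbb E\log|G(o,x;z)|\ge\log A^n(o,x)-(n+1)\,\mathbb E\log(z-V_o).$$
Combining this with (14), we obtain the entropy inequality
$$\int S_n\,d\omega_z\ge n\log d-(n+1)\,\mathbb E\log(z-V_o).$$
By (13),
$$\omega_z(\mathcal A)\ge1-\frac{\mathbb E\log(z-V_o)}{\log d}\qquad(z>E_+).$$
As $z\downarrow E_+$, the right side has a positive limit, while $\omega_z$ converges weakly to the point mass at $E_+$. So $\mathcal A$ has positive measure in every left neighbourhood of $E_+$. The last assertion of (a) follows from $\mathbb E\log(E_+-V_o)<\log(E_+-\mathbb EV_o)$. ∎

**Proof of Theorem 1(b).** Take $\pi_n(x)=A^n(o,x)/N_n$ on the sphere of radius $n$. For $x$ on this sphere, $G(o,x;z)\sim-A^n(o,x)z^{-n-1}$ at infinity. Letting $z\to\infty$ in (14) gives
$$\int S_n\,d\omega_\infty\ge\log N_n-(n+1)\log\operatorname{cap}\sigma .$$
By (13), $\omega_\infty(\mathcal A)\log d\ge\log(\mathrm{geo}/\operatorname{cap}\sigma)>0$.

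For the uniform law, $\sigma\subset[-\rho-\lambda,\rho+\lambda]$, so $\operatorname{cap}\sigma\le(\rho+\lambda)/2$. This gives the stated range of $\lambda$. ∎

## 7. Proof of Theorem 2

Let $\pi_n$ be the law of simple random walk, and let $h_n=-\sum_x\pi_n(x)\log\pi_n(x)$. This sequence is subadditive, so $h=\lim h_n/n$ exists. We first turn Lemma 9 into a bound at each finite scale.

**Lemma 10.** *If $E\in\sigma(A)+U$ is singular, then $S_n(E)\le\log(8ep_+)+h_n-nh$ for every $n\ge1$.*

*Proof.* By (3),
$$\frac{G(x,w)G(w,y)}{G(x,y)}=\frac1{V_w-\Sigma_w}-\frac1{V_w-\zeta},\qquad\zeta=\Sigma_w-\frac{\phi_w(x)\phi_w(y)}{G^{(w)}(x,y)}.$$
The second term is omitted if $G^{(w)}(x,y)=0$. Since $\zeta$ does not depend on $V_w$, the modulus of this expression exceeds $t$ with probability at most $8p_+/t$. Its expected logarithm is therefore at most $C_*=\log(8ep_+)$.

Put $a_n=S_n-h_n=\sum_x\pi_n(x)\,\mathbb E\log|G(o,x)|$. The Markov property and transitivity give $a_{n+m}\ge a_n+a_m-C_*$. Hence
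$$\frac{a_n-C_*}n\le\limsup_{k\to\infty}\frac{a_{kn}}{kn}\le-h,$$
where the last inequality is Lemma 9. ∎

Choose $\varepsilon>0$ with $J\subset[\rho+2\varepsilon,d-2\varepsilon]$. Put
$$n=\Big\lceil\frac{2\log(1/\lambda)}{\log(d/(d-\varepsilon))}\Big\rceil,\qquad\psi(x)=\frac{A^n(o,x)}{2(d-\varepsilon)^{n+1}},\qquad\vartheta=\frac{\rho+\varepsilon}{\rho+2\varepsilon}.$$
Let $R=Nn$, where $N$ is a large fixed integer with $\vartheta^N\le d^{-2}$. Below, $x\in\operatorname{supp}\pi_n$, so $\frac12d^{-n-1}\le\psi(x)\le1$.

We have $\sum_x\pi_n(x)\log(\psi(x)/\pi_n(x))\ge2\log(1/\lambda)-O(1)$. Since $p_+=O(1/\lambda)$, the bound in Lemma 10 is at most $(1+o(1))\log(1/\lambda)$. So for small $\lambda$, every singular $E\in J$ satisfies
$$\sum_x\pi_n(x)\,\mathbb E\log\frac{\psi(x)}{|G(o,x;E)|}\ge1.\tag{16}$$
On the other hand, let $\widetilde G$ be the resolvent of $A+\widetilde V$, where $|\widetilde V|\le\varepsilon$. The expansion (15) gives
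$$|\widetilde G(o,x;E)|\ge2\psi(x)\qquad(E\in J).\tag{17}$$

**Proof of (a).** Let $G^0$ be the resolvent of $A$, and let $\operatorname{Im}z>0$. As a function of finitely many $V_w$ in the lower half-plane, $G(o,x;z)$ is analytic and bounded by $1/\operatorname{Im}z$. The law of $V_w$ is the harmonic measure of that half-plane at $-i\lambda$. By Jensen's inequality, replacing $V_w$ by $-i\lambda$ throughout a ball does not increase $\mathbb E\log|G(o,x;z)|$.

As the ball grows, the modified entry converges to $G^0(o,x;z+i\lambda)$, uniformly in the remaining potential. To see this, approximate $G^0(z+i\lambda)\delta_o$ by finitely supported vectors and use the resolvent bound $1/\operatorname{Im}z$. Now let $z=E+i\eta$ with $\eta\downarrow0$. By (5) the variables $\log^+|G|$ are uniformly integrable, so Fatou's lemma gives
$$\mathbb E\log|G(o,x;E)|\ge\log|G^0(o,x;E+i\lambda)|$$
at every regular $E\in J$.

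Splitting the series $G^0(z)=-\sum_kA^kz^{-k-1}$ at $k=R$ gives
$$|G^0(o,x;E+i\lambda)-G^0(o,x;E)|\le R\lambda\,|G^0(o,x;E)|+\vartheta^R/\varepsilon .$$
Here $R\lambda\to0$ and $\vartheta^R\le d^{-2n}$. By (17), $|G^0(o,x;E+i\lambda)|\ge\psi(x)$ for small $\lambda$. This is incompatible with (16), so $J$ contains no singular energy. ∎

**Proof of (b).** We first show that $|G(o,x;E)|<\psi(x)$ is rare. The size of $B_R(o)$ is polynomial in $1/\lambda$, and $W_o$ has all moments. So $|V|\le\varepsilon$ on $B_R(o)$, except with probability smaller than any power of $\lambda$. On this event take $\widetilde V=V1_{B_R(o)}$.

On finitely supported vectors,
$$G(z)=-\sum_{k<R}z^{-k-1}H^k+z^{-R}G(z)H^R.$$
Also $H^k\delta_o=(A+\widetilde V)^k\delta_o$ for $k\le R$. Therefore
$$|G(o,x;E)-\widetilde G(o,x;E)|\le\vartheta^R\big(|\langle\delta_x,G(E+i0)\xi\rangle|+1/\varepsilon\big),$$
where $\xi=(\rho+\varepsilon)^{-R}H^R\delta_o$ has norm at most one and does not depend on $E$. The weak-type inequality for Cauchy transforms gives
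$$\big|\{E:|\langle\delta_x,G(E+i0)\xi\rangle|>t\}\big|\le C/t.$$
By (17), the set of $E\in J$ with $|G(o,x;E)|<\psi(x)$ has measure $O(d^n\vartheta^R)$. Given $m$, a large choice of $N$ thus yields
$$\int_J\mathbb P\big(|G(o,x;E)|<\psi(x)\big)\,dE=O(\lambda^{2m+2}).\tag{18}$$

Next we show that, uniformly in $x$ and in regular $E\in J$,
$$\big\|\log^-|G(o,x;E)|\big\|_{L^2(\mathbb P)}=O(\log^3(1/\lambda)).\tag{19}$$
Let $\Gamma$ be a geodesic from $o$ to $x$, and let $\Lambda$ consist of $\Gamma$ and its neighbours. Then $|\Lambda|=O(n)$. By (1), $|G(o,x)|=|F|/|\det(M_\Lambda+V_\Lambda)|$, where $F$ is a cofactor.

The $\Gamma\times\Gamma$ block of $M_\Lambda+V_\Lambda$ is tridiagonal, with ones next to the diagonal. So $F$, as a multi-affine polynomial in $(V_w)_{w\in\Lambda\setminus\Gamma}$, has top coefficient $\pm1$. Factoring out one variable at a time gives
$$|F|=\prod_{w\in\Lambda\setminus\Gamma}|V_w-\zeta_w|,$$
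where $\zeta_w$ does not depend on $V_w$. Each $\log^-|V_w-\zeta_w|$ has $L^2$ norm $O(\log(1/\lambda))$.

The modulus of the determinant is at most the product of $1+|X|$ over all matrix entries $X$. By (1) and (5), each $\log(1+|X|)$ also has $L^2$ norm $O(\log(1/\lambda))$. There are $O(n^2)$ entries, and (19) follows.

Since $\psi\le1$, we have $\log(\psi/|G|)\le1_{\{|G|<\psi\}}\log^-|G|$. Integrate (16) over $J\setminus\mathcal A$, and apply Cauchy–Schwarz with (18) and (19). This gives $|J\setminus\mathcal A|=O(\lambda^m)$. ∎

## References

[AL] A. Aggarwal, P. Lopatto, *Mobility edge for the Anderson model on the Bethe lattice*, arXiv:2503.08949.

[ASW] M. Aizenman, R. Sims, S. Warzel, *Stability of the absolutely continuous spectrum of random Schrödinger operators on tree graphs*, Probab. Theory Related Fields 136 (2006).

[AW1] M. Aizenman, S. Warzel, *Resonant delocalization for random Schrödinger operators on tree graphs*, J. Eur. Math. Soc. 15 (2013).

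[AW2] M. Aizenman, S. Warzel, *Boosted Simon–Wolff spectral criterion and resonant delocalization*, arXiv:1412.3681.

[AWe] M. Aizenman, J. Wehr, *Rounding effects of quenched randomness on first-order phase transitions*, Comm. Math. Phys. 130 (1990).

[BO] S. Becker, I. Oltman, *Disorder on the hyperbolic square lattice I: Anderson delocalization and absolutely continuous spectrum*, arXiv:2609.20798.

[D] S. Denisov, *On the preservation of absolutely continuous spectrum for Schrödinger operators*, arXiv:math-ph/0501046.

[DS] R. Drogin, C. Smart, *The regular tree Anderson model at low disorder*, arXiv:2511.10564.

[Du] P. Duren, *Theory of $H^p$ Spaces*, Academic Press, 1970.

[FHS] R. Froese, D. Hasler, W. Spitzer, *Absolutely continuous spectrum for the Anderson model on a tree: a geometric proof of Klein's theorem*, arXiv:math-ph/0511050.

[JL] V. Jakšić, Y. Last, *Spectral structure of Anderson type Hamiltonians*, Invent. Math. 141 (2000).

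[K] A. Klein, *Extended states in the Anderson model on the Bethe lattice*, Adv. Math. 133 (1998).

[KLW] M. Keller, D. Lenz, S. Warzel, *Absolutely continuous spectrum for random operators on trees of finite cone type*, J. Anal. Math. 118 (2012).

[KS] A. Klein, C. Sadel, *Absolutely continuous spectrum for random Schrödinger operators on the Bethe strip*, arXiv:1101.4328.

[LN] R. Lyons, F. Nazarov, *Perfect matchings as IID factors on non-amenable groups*, European J. Combin. 32 (2011).

[LNW] F. Lehner, M. Neuhauser, W. Woess, *On the spectrum of lamplighter groups and percolation clusters*, Math. Ann. 342 (2008).

[LP] R. Lyons, Y. Peres, *Probability on Trees and Networks*, Cambridge University Press, 2016.

[O] OpenAI, *Absolutely continuous spectrum for weak-disorder Anderson models in dimensions at least three*, preprint, September 2026, github.com/openai/math.

[S] C. Sadel, *Absolutely continuous spectrum for random Schrödinger operators on the Fibonacci and similar tree-strips*, arXiv:1304.3862.

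[SW] B. Simon, T. Wolff, *Singular continuous spectrum under rank one perturbations and localization for random Hamiltonians*, Comm. Pure Appl. Math. 39 (1986).
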